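\documentclass[12pt, reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsfonts, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
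\newcommand{\Dsg}{\mathsf{D}_{\mathrm{sg}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\CH}{CH}

\title{Stable Equivalence and Gorenstein Liaison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The glicci conjecture predicts that every arithmetically Cohen--Macaulay subscheme of $\PP^n$ is in the Gorenstein liaison class of a complete intersection. Somasundaram recently proved it, over infinite fields, for points, for curves, and for schemes defined by monomial ideals. We prove it in every dimension and over every field, and we show that basic double G-links suffice.

We then go beyond the Cohen--Macaulay case and extend Rao's theorem to every codimension: two unmixed homogeneous ideals of height $c$ are evenly G-linked if and only if the $c$-th syzygy modules of their quotients are stably equivalent. Moreover, even G-liaison coincides with G-biliaison. The same statements hold in regular local rings that contain a field or are unramified.
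\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Liaison theory sorts the subschemes of projective space into classes, so that a question about one scheme can be moved to a more convenient scheme in its class. To use it, one would like to know which schemes are in the class of a complete intersection and, more generally, when two given schemes are in the same class.

In codimension two, links by complete intersections give complete answers. A scheme is in the class of a complete intersection exactly when it is arithmetically Cohen--Macaulay \cite{PS74}, and Rao \cite{Rao79, Rao81} showed that even liaison classes correspond to stable equivalence classes of syzygy modules. Both statements fail in higher codimension, where complete intersection liaison has many further invariants. Gorenstein liaison (G-liaison), introduced by Schenzel \cite{Sch82}, allows links by all arithmetically Gorenstein schemes and is the natural candidate for restoring them. A scheme in the G-liaison class of a complete intersection is called \emph{glicci}.

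\begin{question}[{\cite[Question 1.6]{KMM+01}}]\label{q:glicci}
Are all arithmetically Cohen--Macaulay subschemes of $\PP^n$ glicci?
\end{question}

The answer is known to be yes for determinantal schemes \cite{KMM+01, Gor08}, for arithmetically Gorenstein schemes \cite{CDH05}, and for schemes defined by Cohen--Macaulay Borel-fixed ideals \cite{MN02}, by Stanley--Reisner ideals of weakly vertex decomposable complexes \cite{NR08}, or by geometrically vertex decomposable ideals \cite{KR21}. Migliore and Nagel \cite{MN13} obtained a positive answer for generically Gorenstein schemes at the cost of passing from $\PP^n$ to $\PP^{n+1}$. Faridi, Klein, Rajchgot, and Seceleanu \cite{FKRS25} showed that a monomial ideal is glicci through monomial basic double G-links of shift $1$ exactly when its polarization comes from a weakly vertex decomposable complex and certain auxiliary ideals are generically Gorenstein.

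The strongest previous result is due to Somasundaram \cite{Som26}. He proved that a homogeneous Cohen--Macaulay ideal $I$ in a polynomial ring $R$ over an infinite field is glicci if $\dim R/I\le 2$ or if $I$ is a monomial ideal. Our first result removes these restrictions and controls the type of link.

\begin{introthm}[Corollary \ref{cor:glicci}]\label{intro:glicci}
In a polynomial ring over any field, every homogeneous Cohen--Macaulay ideal of positive height is connected to an ideal generated by variables through finitely many basic double G-links, taken in either direction. In particular, every arithmetically Cohen--Macaulay subscheme of $\PP^n$ is glicci.
\end{introthm}

Question \ref{q:glicci} concerns a single liaison class. Schenzel \cite{Sch82} and Nagel \cite{Nag98} showed that Rao's invariant is constant on every even G-liaison class, which leads to a broader question.

\begin{question}\label{q:rao}
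Does Rao's invariant determine the even G-liaison class in every codimension? Is every even G-liaison a composition of elementary G-biliaisons?
\end{question}

For the first part see \cite[Section 1]{Nag05}, and for the case of curves see \cite[Question 1.4]{Har02}. The second part is asked in \cite[Question 1.3]{Har01} and in the introduction of \cite{Har07}. We answer both affirmatively. Write $\Omega^c$ for a $c$-th syzygy module.

\begin{introthm}[Theorem \ref{thm:main}]\label{intro:main}
Let $I$ and $J$ be unmixed homogeneous ideals of height $c\ge1$ in a polynomial ring $R$ over any field. The following are equivalent:
\begin{enumerate}
\item $I$ and $J$ are connected through finitely many basic double G-links;
\item $I$ and $J$ are evenly G-linked;
\item $\Omega^c(R/I)$ and $\Omega^c(R/J)$ are isomorphic up to a twist and free summands.
\end{enumerate}
\end{introthm}

In particular, the Rao module of a curve in $\PP^n$ determines its even G-liaison class (Corollary \ref{cor:curves}). Also, even G-liaison descends from polarizations with no generically Gorenstein hypothesis (Corollary \ref{cor:specialize}). The proof applies to local rings too, where we identify the exact obstruction for basic double G-links.

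\begin{introthm}[Theorem \ref{thm:local}]
Let $R$ be a regular local ring. The analogue of Theorem \ref{intro:main} holds in $R$ if and only if the Chow groups of $R$ vanish in positive codimension. In particular, it holds if $R$ contains a field or is unramified.
\end{introthm}

We do not prove this vanishing for ramified rings, so for them we do not settle the local glicci conjecture.

As in \cite{CH04, CDH05, Som26}, we work with ideals of height two in a Gorenstein ring $S$. Our starting point is the criterion of Casanellas and Hartshorne \cite[Theorem 3.1]{CH04}, which describes G-biliaison on a normal scheme in terms of \emph{layered} modules, that is, modules filtered by maximal Cohen--Macaulay modules of rank one. In Section \ref{s:layered} we prove what we need of it for rings that need not be normal, and we deduce that an extension by a \emph{direct summand} of a layered module may be treated as if it were split. In Section \ref{s:main} we construct a complete intersection $S$ over which all the relevant modules are such summands. The obstruction that remains lies in a Grothendieck group, and it vanishes because that group is generated by complete intersections. The passage from direct summands to a Grothendieck group is modeled on Thomason's classification of dense subcategories \cite{Tho97}.

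We fix an arbitrary field $\kappa$ and set $R=\kappa[x_0,\dots,x_n]$, with the standard grading and irrelevant ideal $\fm$. Until Section \ref{ss:local}, all ideals and primes are homogeneous, modules are graded and (unless we say otherwise) finitely generated, and maps have degree zero. A \emph{form} is a homogeneous element of positive degree, and MCM stands for maximal Cohen--Macaulay.

\section{Modules and Gorenstein liaison: background}

\subsection{Basic double G-links and elementary G-biliaison}

Unmixed ideals are assumed proper. We allow height $n+1$; unmixed ideals of smaller height are saturated. A ring is $G_0$ if it is Gorenstein at its minimal primes.

\begin{defn}
Let $I$ and $J$ be unmixed ideals of $R$ of height $c\ge 1$.
\begin{enumerate}
\item $I$ and $J$ are \textbf{directly G-linked} if $G:I=J$ and $G:J=I$ for an ideal $G$ of height $c$ with $R/G$ Gorenstein. They are \textbf{evenly G-linked} if an even number of direct G-links connects them.
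\item Let $\fb\subseteq I$ have height $c-1$, with $R/\fb$ Cohen--Macaulay and $G_0$. If $\fb\subseteq J$ and $I/\fb\cong (J/\fb)(\ell)$ for some $\ell$, then $I$ and $J$ differ by an \textbf{elementary G-biliaison} on $\fb$.
\item For $\fb$ as in (2) and a form $f$ that is a nonzerodivisor on $R/\fb$, the ideal $fI+\fb$ is a \textbf{basic double G-link} of $I$ on $\fb$.
\end{enumerate}
We write $I\sim J$ for the equivalence relation generated by elementary G-biliaisons, and $\langle I\rangle$ for the class of $I$.
\end{defn}

A basic double G-link is unmixed of height $c$, by the exact sequence
\begin{equation}\label{eq:bdl}
0\to (R/I)(-\deg f)\to R/(fI+\fb)\to R/(\fb+(f))\to 0 .
\end{equation}
Since $\kappa$ may be finite, we use the following lemma in place of general choices. For a module $H$ and a prime $\fp$, put $H(\fp)=H_\fp/\fp H_\fp$.

\begin{lemma}\label{lem:avoid}
Let $H$ be a module over a quotient ring of $R$, and let $\Sigma$ be a finite set of pairwise incomparable primes different from $\fm$.
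\begin{enumerate}
\item Given homogeneous $h_\fp\in H$ for $\fp\in\Sigma$, in every large degree there is an $h\in H$ that is a nonzero multiple of $h_\fp$ in each $H(\fp)$. In particular, in every large degree there is a form lying in exactly the members of a prescribed subset of $\Sigma$.
\item Given two proper subspaces of each $H(\fp)$, $\fp\in\Sigma$, some homogeneous element of $H$ avoids all of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a linear form $\ell_\fp\notin\fp$, and a homogeneous $t_\fp\notin \fp$ lying in all other members of $\Sigma$. For (1), take $h=\sum t_\fp\ell_\fp^{e_\fp}h_\fp$ with suitable exponents. For (2), it suffices by (1) to treat one prime. Choose homogeneous $h_1$ and $h_2$ outside the first and second subspace, respectively, and use $\ell_\fp$ to make their degrees equal. One of $h_1$, $h_2$, $h_1+h_2$ avoids both.
\end{proof}

The next lemma is \cite[Remark 1.13]{GMN13} together with \cite[Theorem 3.5]{Har07}. We recall the proofs to show that they need no assumption on $\kappa$ or $c$.

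\begin{lemma}\label{lem:biliaison}
Basic double G-links generate the relation $\sim$. If $I\sim J$, then $I$ and $J$ are evenly G-linked.
\end{lemma}
\begin{proof}
Multiplication by $f$ shows that a basic double G-link is an elementary G-biliaison. Conversely, let $T=R/\fb$ and let $\theta\colon IT\to JT(\ell)$ be an isomorphism. Choose a form $f\in I$ that is a nonzerodivisor on $T$. Then $g=\theta(f)$ is also a nonzerodivisor, and $gI+\fb=fJ+\fb$ is a basic double G-link of both $I$ and $J$.

Since $T$ is $G_0$, Lemma \ref{lem:avoid} applied to $\Hom(\omega_T,T)$ embeds a twist of $\omega_T$ in $T$. Multiplying by $f^2$, we may assume that its image $\fw$ lies in $\fm IT$. Both $T/\fw$ and $T/\theta(\fw)$ are Gorenstein of dimension $\dim T-1$ \cite[Proposition 3.3.18]{BH98}. They link $I$ and $J$, respectively, to the annihilator of the nonzero module $IT/\fw\cong (JT/\theta(\fw))(\ell)$.
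\end{proof}

\subsection{Admissible modules}\label{ss:admissible}

In this subsection and in Section \ref{s:layered}, let $2\le c\le n+1$ and let $S=R/\fa$, where $\fa$ is a complete intersection of height $c-2$. Thus $S$ is Gorenstein and $\dim S\ge2$. Modules and heights are taken over $S$. We identify an unmixed ideal $I\subset S$ of height two with its preimage in $R$, so that $\langle I\rangle$ is defined.

A module $N$ is \textbf{free of rank $r$ in codimension one} if $N_\fp\cong S_\fp^r$ whenever $\hgt\fp\le1$. Its determinant is then $\det N=(\bigwedge^rN)^{**}$. Since $S$ satisfies Serre's condition $S_2$, the reflexive modules that are free of rank one in codimension one form a group under the reflexive tensor product \cite[Section 2]{Har07}. We write this group additively and work modulo twists. The determinant is additive on short exact sequences of modules that are free in codimension one, and it is preserved by maps that are isomorphisms in codimension one. In particular, $\det N=0$ if $N$ also has finite projective dimension.

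\begin{defn}
A module $N$ is \textbf{admissible} of rank $r$ if it is free of rank $r$ in codimension one, $\depth N_\fp\ge1$ when $\hgt\fp=2$, and $\depth N_\fp\ge2$ when $\hgt\fp\ge3$. It is \textbf{orientable} if it is admissible and $\det N=0$. A \textbf{layer} is an admissible MCM module of rank one. A module is \textbf{layered} if it has a finite filtration whose factors are layers.
\end{defn}

\begin{lemma}\label{lem:admissible}
\begin{enumerate}
\item Extensions of admissible modules are admissible.
\item Let $X$ and $N$ be admissible of ranks $s$ and $r$, with $X$ MCM. If the cokernel of a map $X\to N$ is free of rank $r-s$ in codimension one, then the map is injective and its cokernel is admissible.
\item The orientable modules of rank one are the twists of $S$ and of unmixed ideals of height two. The ideal is determined by the module.
\item An orientable MCM module embeds in a free module with orientable MCM cokernel.
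\end{enumerate}
\end{lemma}
\begin{proof}
The associated primes of an admissible module are minimal primes of $S$. This gives the injectivity in (2), and the rest of (1) and (2) is the depth lemma. In (3), the map $N\to N^{**}\cong S(e)$ is injective and is an isomorphism in codimension one. Its image is $I(e)$ with $\hgt I\ge2$, and the depth condition says exactly that $S/I$ has no associated prime of height at least $3$. For (4), every MCM module over a Gorenstein ring embeds in a free module with MCM cokernel. At primes of height at most one this cokernel has finite projective dimension, so it is free.
\end{proof}

\section{Layered modules and basic double G-links}\label{s:layered}

\subsection{Frames}

In this subsection we attach a G-biliaison class to a module. The method is that of \cite[Section 3]{CH04}, adapted to rings that need not be normal and to arbitrary fields. See \cite[Section 2]{Som26} for related statements on basic elements over infinite fields.

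\begin{lemma}\label{lem:general}
Let $A$ be a layer. For $i=1,2$, let $N\to N_i\to N_i'$ be surjections of admissible modules, where $N_i$ has rank at least $2$ and $N_i'$ has rank at least $1$. Then for some $d$ there is a map $b\colon A(-d)\to\fm N$ that is nonzero in $N_1(\fp)$ and $N_2(\fp)$ whenever $\hgt\fp\le1$, and nonzero in $N_1'(\fp)$ and $N_2'(\fp)$ whenever $\hgt\fp=0$.
\end{lemma}
\begin{proof}
Put $H=\Hom(A,N)$. If $\hgt\fp\le1$, a generator of $A_\fp$ identifies $H(\fp)$ with $N(\fp)$, so $H(\fp)$ maps onto $N_i(\fp)$ and $N_i'(\fp)$. Fix a finite set $\Sigma_0$ of height one primes such that every minimal prime lies in one of them. Homogeneous elements of $H$ that are linearly independent in $N_i(\fp)$ for all $\fp\in\Sigma_0$ are independent at all minimal primes, hence at all but finitely many primes of height one. The same holds for $N_i'$.

By Lemma \ref{lem:avoid}(2), choose a homogeneous $h\in H$ that is nonzero in $N_1'(\fp)$ and $N_2'(\fp)$ for all $\fp\in\Sigma_0$. Let $\Sigma_1$ be the finite set of height one primes at which $h$ vanishes in $N_1(\fp)$ or $N_2(\fp)$. It is disjoint from $\Sigma_0$. By the same lemma, choose a homogeneous $h'$ outside the span of $h$ in $N_1(\fp)$ and in $N_2(\fp)$ for all $\fp\in\Sigma_0\cup\Sigma_1$. Let $\Sigma_2$ consist of $\Sigma_0$ and the finitely many height one primes outside $\Sigma_1$ at which $h,h'$ are dependent in $N_1(\fp)$ or $N_2(\fp)$.

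Choose a form $f$ in every member of $\Sigma_1$ and in no member of $\Sigma_2$. It is a nonzerodivisor, since $\Sigma_0\subseteq\Sigma_2$. In every large degree there is a form $g$ in every member of $\Sigma_2$ and in no minimal prime of $(f)$. After replacing $f$ by a power, we can therefore arrange that $b=fh+gh'$ is homogeneous. On $\Sigma_1$ it is a nonzero multiple of $h'$, and on $\Sigma_2$ it is a nonzero multiple of $h$. At every other height one prime, $h$ and $h'$ are independent and $f$ and $g$ do not both vanish. So $b$ has the required properties.
\end{proof}

\begin{defn}
Let $N$ be admissible of rank $r\ge1$, and let $\alpha=(A_1,\dots,A_{r-1})$ be layers with $\det N=\sum\det A_i$. A \textbf{frame of type $\alpha$} is a list of maps $a_i\colon A_i(-d_i)\to N$, with arbitrary integers $d_i$, such that the quotient $N/(a_1,\dots,a_{r-1})$ by their images is a twist of an unmixed ideal of height two. This is the \textbf{ideal of the frame}.
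\end{defn}

By Lemma \ref{lem:admissible}(2), the sum of the maps in a frame is injective, and the quotient by any part of a frame is admissible. We will recognize frames as follows:
\begin{itemize}
\item[$(*)$] If $N/(a_1,\dots,a_{r-1})$ is free of rank one in codimension one and some $a_i$ has image in $\fm N$, then the $a_i$ form a frame.
\end{itemize}
Indeed, the quotient is orientable of rank one. It needs as many generators as the rank two module obtained by omitting $a_i$, so it is not a twist of $S$.

\begin{proposition}\label{prop:frames}
Let $N$ and $\alpha$ be as above, with $r\ge2$.
\begin{enumerate}
\item If $M\to N$ is a surjection with $M$ admissible, then $N$ has a frame of type $\alpha$ whose maps lift to $\fm M$.
\item The ideals of any two frames of type $\alpha$ are equivalent under $\sim$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), choose $a_j\colon A_j(-d_j)\to\fm M$ successively, applying Lemma \ref{lem:general} to the surjection $M\to N/(a_1,\dots,a_{j-1})$. Then use $(*)$.

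For (2), let $(a_i)$ and $(a_i')$ be frames. We exchange their members one at a time for common members $b_1,\dots,b_{r-1}$. Suppose that $b_1,\dots,b_{j-1}$ have been substituted in both. Apply Lemma \ref{lem:general} with $A=A_j$,
\[
N_1=N/(b_1,\dots,b_{j-1},a_{j+1},\dots,a_{r-1}),\qquad N_1'=N_1/(a_j),
\]
and with $N_2,N_2'$ defined likewise from the $a_i'$. By $(*)$, the resulting map $b_j$ can replace $a_j$ and $a_j'$. It remains to see that this does not change the class of the ideal, and by symmetry we consider only the first frame.

Write $N_1/(a_j)\cong I(e)$ and $N_1/(b_j)\cong I'(e')$. The maps $a_j$ and $b_j$ are independent in $N_1(\fp)$ for each minimal prime $\fp$. Hence $b_j$ embeds a twist of $A_j$ as an ideal $\fb\subseteq I$, and $a_j$ embeds a twist of $A_j$ as an ideal $\fb'\subseteq I'$. Since $\fb$ is a proper ideal and a layer, $S/\fb$ is Cohen--Macaulay of codimension one. It is $G_0$, because at its minimal primes $\fb$ is generated by a nonzerodivisor of the Gorenstein ring $S$. The same holds for $\fb'$. Now
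\[
(I/\fb)(e)\cong N_1/(a_j,b_j)\cong (I'/\fb')(e').
\]
As $I$ contains a nonzerodivisor on $S/\fb$, the annihilator of the left side is $\fb$. Likewise that of the right side is $\fb'$. So $\fb=\fb'$, and $I$ and $I'$ differ by an elementary G-biliaison on $\fb$.
\end{proof}

\begin{notation}
Let $N$ be admissible, and let $\alpha$ be a list of $m\ge0$ layers whose determinants add up to $\det N$. Choose a free module $F$ such that $N\oplus F$ has rank at least $m+2$, and complete $\alpha$ with copies of $S$ to the length of a frame of $N\oplus F$. We write $\lambda(N;\alpha)$ for the class of the ideal of such a frame. If $N$ is orientable and $\alpha$ is empty, we write $\lambda(N)$.
\end{notation}

A frame of $N\oplus F$, together with a basis of a free module $F'$, is a frame of $N\oplus F\oplus F'$ with the same ideal. So $\lambda(N;\alpha)$ is well defined by Proposition \ref{prop:frames}. It is unchanged if we twist $N$, add a free summand to $N$, reorder or twist the layers, or delete free layers. For an unmixed ideal $I$ of height two we have $\lambda(I)=\langle I\rangle$.

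\begin{proposition}\label{prop:layered}
Let $0\to X\to N\to N'\to0$ be exact, where $X$ is layered with list of factors $\beta$. If $\lambda(N';\alpha)$ is defined, then $\lambda(N;\alpha,\beta)=\lambda(N';\alpha)$.
\end{proposition}
\begin{proof}
By induction on the length of $\beta$, we may assume that $X$ is a layer. Add a free module of large rank to $N$ and $N'$. By Proposition \ref{prop:frames}(1), $N'$ has a frame that lifts to $N$. The lifts and the inclusion of $X$ form a frame of $N$ with the same ideal.
\end{proof}

\subsection{Direct summands of layered modules}

\begin{defn}
For orientable modules $N_1$ and $N_2$, write $N_1\approx N_2$ if $\lambda(N\oplus N_1)=\lambda(N\oplus N_2)$ for every orientable $N$. The equivalence classes form a commutative monoid $\mathbb M$ under direct sum, in which free modules represent $0$.
\end{defn}

\begin{proposition}\label{prop:split}
Let $X$ be an orientable module that is a direct summand of a layered module. For every exact sequence $0\to X\to N\to N'\to0$ with $N'$ orientable, we have $N\approx N'\oplus X$. Moreover, $X$ is invertible in $\mathbb M$.
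\end{proposition}
\begin{proof}
Let $X\oplus X'$ be layered with list of factors $\beta$, and put $P=N\oplus X'\oplus X$. There are exact sequences
\[
0\to X'\oplus X\to P\to N\to0\qquad\text{and}\qquad 0\to X\oplus X'\to P\to N'\oplus X\to0 .
\]
The first is split, and the second uses the given embedding of $X$ in $N$. Proposition \ref{prop:layered} gives $\lambda(N)=\lambda(P;\beta)=\lambda(N'\oplus X)$. The same applies after adding any orientable module to $N$ and $N'$, so $N\approx N'\oplus X$. Finally, $X$ is MCM, and applying the result to the embedding of Lemma \ref{lem:admissible}(4) gives an inverse of $X$.
\end{proof}

In particular, dividing by a free submodule does not change the class in $\mathbb M$, provided that the quotient is orientable. The next proposition rests on liaison addition; compare \cite{HMN08}.

\begin{proposition}\label{prop:ci}
Let $B\subset S$ be an ideal of height one with $S/B$ Gorenstein. Let $g$ be a form that is a nonzerodivisor on $S$ and on $S/B$, and put $G=B+(g)$. Then $G(a)\approx0$ for every integer $a$.
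\end{proposition}
\begin{proof}
By the existence of frames, every orientable module is equal in $\mathbb M$ to a twist of an unmixed ideal $I$ of height two. So it suffices to show that $\lambda(I\oplus G(a))=\langle I\rangle$ for all such $I$ and all $a$.

Choose a form $h\in I$ that is a nonzerodivisor on $S$, $S/B$, and $S/(g)$. After replacing $h$ by a large power, Lemma \ref{lem:avoid}(1) gives a form $f$ of degree $a+\deg h-\deg g$ that is a nonzerodivisor on $S/(h)$. Put
\[
I_1=fI+(h),\qquad I_2=gI_1+hG=gI_1+hB .
\]
Then $I_1$ is a basic double G-link of $I$ on $(h)$. The ring $S/hB$ is an extension of $S/(h)$ by a twist of $S/B$, so it is Cohen--Macaulay and $g$ is a nonzerodivisor on it. It is $G_0$, because $(h)$ and $B$ have no minimal prime in common. Thus $I_2$ is a basic double G-link of $I_1$ on $hB$, and $\langle I_2\rangle=\langle I\rangle$. On the other hand, there are exact sequences
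\begin{gather*}
0\to S(-\deg f-\deg h)\to I(-\deg f)\oplus S(-\deg h)\to I_1\to0,\\
0\to S(-\deg g-\deg h)\to I_1(-\deg g)\oplus G(-\deg h)\to I_2\to0 .
\end{gather*}
They give $I_2\approx I(-\deg f-\deg g)\oplus G(-\deg h)$, which is a twist of $I\oplus G(a)$.
\end{proof}

\section{Derived categories and Gorenstein liaison: background}

The results of this section are known or standard. We prove them in the form that we need. For a quotient $T$ of $R$, let $\mathsf D(T)$ be the derived category of graded $T$-modules, with cohomological indexing and truncation functor $\tau_{\ge1}$. Two modules are \textbf{stably isomorphic} if they become isomorphic after adding free summands.

\subsection{The deficiency complex}

Fix a bounded resolution $E$ of $R$ by graded injective modules.

\begin{defn}
The \textbf{deficiency complex} of an unmixed ideal $I\subset R$ of height $c$ is the complex of $R/I$-modules $C(I)=\tau_{\ge1}\bigl(\Hom_R(R/I,E)[c]\bigr)$.
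\end{defn}

Its cohomology modules are $\Ext^{c+i}_R(R/I,R)$ for $i\ge1$, and
\begin{equation}\label{eq:syz}
C(I)\cong\tau_{\ge1}\RHom_R(\Omega^c(R/I),R)\quad\text{in }\mathsf D(R).
\end{equation}
Suppose that $S=R/\fa$ is as in Section \ref{ss:admissible}, with $\fa\subseteq I$. Then $\Hom_R(S,E)[c-2]$ is a complex of injective $S$-modules quasi-isomorphic to a twist $S(\sigma)$. By adjunction,
\begin{equation}\label{eq:overS}
C(I)\cong\tau_{\ge1}\bigl(\RHom_S(S/I,S)[2]\bigr)(\sigma)\quad\text{in }\mathsf D(S).
\end{equation}

\begin{lemma}\label{lem:stable}
Let $T$ be $R$ or $S$. Two $T$-modules $K$ and $K'$ of finite projective dimension are stably isomorphic if and only if $\tau_{\ge1}\RHom_T(K,T)\cong\tau_{\ge1}\RHom_T(K',T)$ in $\mathsf D(T)$.
\end{lemma}
\begin{proof}
The condition is clearly necessary. Conversely, dualize a finite free resolution of $K$, and extend it to negative degrees by a free resolution of $K^*$. This gives a bounded above complex $Q$ of finitely generated free modules that represents $\tau_{\ge1}\RHom_T(K,T)$, and $K$ is the cokernel of $(Q^1)^*\to(Q^0)^*$. Now $Q$ is the direct sum of a minimal complex, which is determined by the object of $\mathsf D(T)$, and a split exact complex. The latter contributes a free summand to the cokernel.
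\end{proof}

\begin{proposition}[Schenzel \cite{Sch82}, Nagel \cite{Nag98}]\label{prop:invariant}
If $I$ and $J$ are evenly G-linked, then $C(I)\cong C(J)(a)$ in $\mathsf D(R)$ for some $a$.
\end{proposition}
\begin{proof}
Let $I$ be directly linked to $L$ by $G$. It suffices to describe $C(I)$, up to twist, in terms of $L$ alone. Put $D=\RHom_R(-,R)[c]$ and $W=H^0D(R/L)$. We have $D(R/G)\cong (R/G)(e)$ for some $e$, and $W$ embeds in this module with cokernel $(R/I)(e)$. Applying $D$ gives an exact triangle $D(R/I)(-e)\to R/G\to D(W)$. The second map factors through the biduality map $\delta\colon R/L\to D(W)$, which is injective on $H^0$ because $L$ is unmixed. The octahedral axiom yields an exact triangle
\[
L/G\to D(R/I)(-e)\to\cone(\delta)[-1].
\]
Its first term lies in degree $0$ and its last in degrees at least $1$. Hence $C(I)(-e)\cong\cone(\delta)[-1]$.
\end{proof}

\begin{lemma}\label{lem:descent}
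Let $\fq\subset R$ be an ideal. Let $C$ and $C'$ be bounded complexes of $R/\fq$-modules, not necessarily finitely generated, with finitely generated cohomology. If $C\cong C'$ in $\mathsf D(R)$, then there is a $t$ such that $C\cong C'$ in $\mathsf D(R/\fa)$ for every $\fa\subseteq\fq^t$.
\end{lemma}
\begin{proof}
In a bounded complex with finitely generated cohomology, every finitely generated subcomplex lies in a finitely generated one whose inclusion is a quasi-isomorphism. (Adjoin cycles that generate the cohomology, and then, descending from the top degree, adjoin elements that kill the excess cohomology.) So we may assume that $C$ and $C'$ are finitely generated.

Let $C'\to E'$ be a bounded injective resolution over $R$. The given isomorphism is represented by a quasi-isomorphism $C\to E'$. Both maps land in the $\fq$-power torsion subcomplex $\Gamma_\fq E'$. This subcomplex is quasi-isomorphic to $E'$, since the cohomology of $E'$ is torsion. Applying the first paragraph inside $\Gamma_\fq E'$ gives quasi-isomorphisms $C\to Z\leftarrow C'$ with $Z$ finitely generated and torsion. Some $\fq^t$ kills $Z$.
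\end{proof}

\subsection{The singularity category}\label{ss:sing}

Let $S$ be as in Section \ref{ss:admissible}. Let $\Dsg(S)$ be the quotient of the bounded derived category of finitely generated graded $S$-modules by the perfect complexes. We use the following results of Buchweitz \cite{Buc21} and of Auslander and Buchweitz \cite{AB89}, in their graded form.
\begin{enumerate}
\item[(S1)] Every object of $\Dsg(S)$ is isomorphic to an MCM module. Two MCM modules are isomorphic in $\Dsg(S)$ if and only if they are stably isomorphic.
\item[(S2)] If $X_1\to Z\to X_3$ is an exact triangle in $\Dsg(S)$ with $X_1$ and $X_3$ MCM, then $Z$ is isomorphic to the middle term of an exact sequence $0\to X_1\to X_2\to X_3\to0$.
\item[(S3)] Every module $N$ fits into an exact sequence $0\to K\to X\to N\to0$, with $X$ MCM and $K$ of finite projective dimension.
\end{enumerate}

\begin{notation}\label{not:X}
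Let $M$ be an $S$-module supported in codimension at least two. We write $X(M)$ for the MCM module given by (S3) for a first syzygy module $N$ of $M$.
\end{notation}

In $\Dsg(S)$ we have $X(M)\cong M[-1]$, so $X(M)$ is unique up to stable isomorphism. It is orientable. Indeed, if $\hgt\fp\le1$, then $N_\fp$ is free, so $K_\fp$ is an MCM module of finite projective dimension and is free as well. Its rank is constant, since $K$ has a finite free resolution, and $\det K=\det N=0$.

\subsection{The Grothendieck group}

Let $\cM^c$ be the category of $R$-modules supported in codimension at least $c$. The following is the graded form of a statement that goes back to Claborn and Fossum \cite{CF68}; see also \cite{Smo87}.

\begin{proposition}\label{prop:K0}
The group $K_0(\cM^c)$ is generated by the classes of the modules $(R/G)(a)$, where $G$ is a complete intersection of height $c$.
\end{proposition}
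\begin{proof}
For $M\in\cM^c$, let $z(M)=\sum_{\hgt\fp=c}\operatorname{length}(M_\fp)[\fp]$ be its cycle. We first show, by induction on $c$, that the cycles of complete intersections generate all cycles of codimension $c$. This is clear for $c=0$ and $c=n+1$, so let $1\le c\le n$. The Chow group $\CH^c(\PP^n)$ is generated by a linear subspace \cite[Example 1.9.3]{Ful98}. It therefore suffices to treat the cycles $z(R/(\fp_0,f))$, where $\fp_0$ is a prime of height $c-1$ and $f\notin\fp_0$ is a form.

By induction, $[\fp_0]=\sum n_i\,z(R/G_i)$ for complete intersections $G_i$ of height $c-1$. Let $\fp_0,\dots,\fp_s$ be all their minimal primes. For a form $h$ outside every $\fp_j$, the associativity formula \cite[Lemma A.2.7]{Ful98} gives
\[
z(R/(\fp_0,h))=\sum n_i\,z(R/(G_i,h)),
\]
and each $(G_i,h)$ is a complete intersection. Choose such an $h$ of large degree. By Lemma \ref{lem:avoid}(1), there is a form $w$ of degree $\deg hf$ that lies in exactly those $\fp_j$ that do not contain $f$. Then $h'=hf+w$ is outside every $\fp_j$. Since $w\in\fp_0$, we get $z(R/(\fp_0,f))=z(R/(\fp_0,h'))-z(R/(\fp_0,h))$. This proves the claim on cycles.

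We now prove the proposition by descending induction on $c$. For $c=n+1$, the group is generated by the twists of $R/\fm$. Let $c\le n$, and let $\Gamma$ be the subgroup in question. A complete intersection $(G,f)$ of height $c+1$ has class $[R/G]-[(R/G)(-\deg f)]$, so by induction $\Gamma$ contains the image of $K_0(\cM^{c+1})$. Modulo this image, $[(R/\fp)(-1)]=[R/\fp]$ for $\fp$ of height $c$, as multiplication by a linear form outside $\fp$ shows. By prime filtrations, the class of a module modulo this image thus depends only on its cycle. The claim on cycles finishes the proof.
\end{proof}

\section{Stable equivalence and Gorenstein liaison}\label{s:main}

\subsection{A complete intersection with many layered modules}

\begin{notation}\label{not:St}
Let $c\ge2$, and let $y_0,\dots,y_{c-2},u$ be a regular sequence of forms of the same degree in $R$. Let $\fq$ be the ideal that they generate. For $t\ge2$, put
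\[
f_j=y_j^t-y_{j-1}u^{t-1}\quad(1\le j\le c-2),\qquad \fa_t=(f_1,\dots,f_{c-2}),\qquad S_t=R/\fa_t .
\]
\end{notation}

Note that $\fa_t\subseteq\fq^t\cap(y_0,\dots,y_{c-2})$. The ideal $\fa_t+(y_0,u)=(y_0,y_1^t,\dots,y_{c-2}^t,u)$ has height $c$. So $\fa_t$ is a complete intersection of height $c-2$, and $y_0,u$ is a regular sequence on $S_t$. For $c=3$, the ring $S_t$ is pulled back from the cone over a plane curve that meets the line $y_0=0$ in a single smooth point. This total tangency is what makes the next lemma work.

\begin{lemma}\label{lem:E}
Let $S=S_t$. There is a triangulated subcategory $\cE$ of $\Dsg(S)$ that contains all twists of $R/\fq$, and in which every object is isomorphic to a layered module.
\end{lemma}
\begin{proof}
Put $A=(y_0,\dots,y_{c-2})S$. Since $S/A$ is Cohen--Macaulay of codimension one, $A$ is MCM. If a prime $\fp$ of height one contains $A$, then $u\notin\fp$, and the relations $f_j=0$ show that $A_\fp$ is generated by $y_{c-2}$. As $A$ contains the nonzerodivisor $y_0$, it is a layer.

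For $1\le j\le c-1$, put $Q_j=R/(y_0,\dots,y_{j-1},f_j,\dots,f_{c-2})$, so that $Q_1=S/y_0S$ and $Q_{c-1}=S/A$. For $j\le c-2$ we have
\[
Q_j=R/(y_0,\dots,y_{j-1},y_j^t,f_{j+1},\dots,f_{c-2}),
\]
and the listed generators form a regular sequence. So the powers of $y_j$ filter $Q_j$ by twists of $Q_{j+1}$. Consequently $S/y_0S$ has a filtration by twists of $S/A$.

Let $\cE$ be the smallest full subcategory of $\Dsg(S)$ that contains $0$ and the twists of $S/A$ and is closed under isomorphisms and extensions. The module $S/y_0S$ is zero in $\Dsg(S)$. Removing the top factor of its filtration leaves a module in $\cE$ that is isomorphic to a twist of $(S/A)[-1]$. Dividing by the bottom factor leaves a module in $\cE$ that is isomorphic to a twist of $(S/A)[1]$. Hence $\cE$ is closed under $[1]$ and $[-1]$, and so it is triangulated. It contains the twists of $R/\fq$, which is the cokernel of the injective map $u$ on $S/A$.

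Finally, $A\cong(S/A)[-1]$, so $\cE=\cE[-1]$ is also the closure of the twists of $A$ under extensions. By (S2), each of its objects is isomorphic to a layered module.
\end{proof}

The use of the Koszul complex below is familiar from the classification of thick subcategories by Hopkins and Neeman \cite{Nee92}.

\begin{proposition}\label{prop:summand}
Let $M$ be an $R/\fq$-module. For all large $t$, the $S_t$-module $X(M)$ is a direct summand of a layered module.
\end{proposition}
\begin{proof}
Let $P$ be a finite free resolution of $M$ over $R$, and let $\Lambda$ be the Koszul complex on $y_0,\dots,y_{c-2},u$. There are quasi-isomorphisms
\[
P\otimes_R R/\fq\leftarrow P\otimes_R\Lambda\to M\otimes_R\Lambda .
\]
The last complex has zero differential, so it equals $M\oplus M'$ for a bounded complex $M'$ of $R/\fq$-modules. By Lemma \ref{lem:descent}, $P\otimes_RR/\fq\cong M\oplus M'$ in $\mathsf D(S_t)$ for all large $t$. The left side is a bounded complex of free $R/\fq$-modules, so it lies in $\cE$. If the MCM module $X'$ represents $M'[-1]$, it follows that $X(M)\oplus X'\in\cE$. By Lemma \ref{lem:E} and (S1), this module becomes layered after adding a free summand.
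\end{proof}

\subsection{The classification of even G-liaison classes}

\begin{theorem}\label{thm:main}
Let $I$ and $J$ be unmixed ideals of $R$ of height $c\ge1$. The following are equivalent:
\begin{enumerate}
\item $I\sim J$, that is, $I$ and $J$ are connected through finitely many basic double G-links, taken in either direction;
\item $I$ and $J$ are evenly G-linked;
\item $\Omega^c(R/I)$ is stably isomorphic to $\Omega^c(R/J)(a)$ for some $a$;
\item $C(I)\cong C(J)(a)$ in $\mathsf D(R)$ for some $a$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma \ref{lem:biliaison} gives (1)$\Rightarrow$(2), and Proposition \ref{prop:invariant} gives (2)$\Rightarrow$(4). Lemma \ref{lem:stable} and \eqref{eq:syz} give (3)$\Leftrightarrow$(4). We assume (4) and prove (1). If $c=1$, then $I$ and $J$ are principal and differ by an elementary G-biliaison on the zero ideal. So let $c\ge2$.

\smallskip
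\noindent\textbf{Step 1: the choice of $S$.}
By Proposition \ref{prop:K0}, the classes $[R/I]$ and $[R/J]$ in $K_0(\cM^c)$ are integer combinations of finitely many classes $[(R/G_i)(a_i)]$, where the $G_i$ are complete intersections of height $c$. These two identities follow from finitely many short exact sequences in $\cM^c$. Let $\cS$ be the finite set consisting of the terms of those sequences, the $(R/G_i)(a_i)$, and $R/I$ and $R/J$.

Write $G_i=B_i+(g_i)$, with $B_i$ a complete intersection of height $c-1$, and put $g=\prod g_i$. Let $\fc$ be the intersection of the annihilators of the modules in $\cS$, and put $\fd=\fc\cap\bigcap_i B_i$. Then $\hgt\fc\ge c$ and $\hgt\fd\ge c-1$. By homogeneous prime avoidance we can choose, in this order,
\begin{itemize}
\item forms $y_1,\dots,y_{c-2}\in\fd$ such that $g,y_1,\dots,y_{c-2}$ is a regular sequence;
\item a form $y_0\in\fd$ that is a nonzerodivisor modulo $(y_1,\dots,y_{c-2})$;
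\item a form $u\in\fc$ that is a nonzerodivisor modulo both $(y_0,\dots,y_{c-2})$ and $(g,y_1,\dots,y_{c-2})$.
\end{itemize}
Replacing them by powers, we may assume that they have the same degree. We adopt Notation \ref{not:St}. The ideal $\fq$ kills every module in $\cS$. By Proposition \ref{prop:summand} and Lemma \ref{lem:descent}, we can fix $t$ so large that $S=S_t$ has the following properties:
\begin{enumerate}
\item[(a)] for each $M\in\cS$, the module $X(M)$ is a direct summand of a layered module;
\item[(b)] $C(I)\cong C(J)(a)$ in $\mathsf D(S)$.
\end{enumerate}
In addition, $\fa_t\subseteq\fd\subseteq B_i$, and $\fa_t+(g,u)=(g,y_1^t,\dots,y_{c-2}^t,u)$ has height $c$. Hence
\begin{enumerate}
\item[(c)] each $B_iS$ has height one with Gorenstein quotient, and $g_i$ is a nonzerodivisor on $S$ and on $S/B_iS$.
\end{enumerate}
From now on we regard $I$, $J$, and the $G_i$ as ideals of $S$.

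\smallskip
\noindent\textbf{Step 2: $X(S/I)\approx0$ and $X(S/J)\approx 0$.}
By (a) and Proposition \ref{prop:split}, each $X(M)$ with $M\in\cS$ lies in the group of invertible elements of $\mathbb M$. Let $0\to M_1\to M_2\to M_3\to0$ be one of the sequences of Step 1. By (S1) and (S2), there is an exact sequence $0\to X(M_1)\to X_2\to X(M_3)\to0$ with $X_2$ stably isomorphic to $X(M_2)$. Proposition \ref{prop:split} gives
\[
X(M_2)\approx X(M_1)\oplus X(M_3).
\]
So the assignment $M\mapsto X(M)$ respects the relations used in Step 1. It follows that $X(S/I)$ and $X(S/J)$ are integer combinations of the $X((S/G_i)(a_i))$ in this group.

Now consider the sequence $0\to K\to X((S/G_i)(a_i))\to G_i(a_i)\to0$ of (S3). Since $\depth G_i=\dim S-1$, the module $K$ is MCM. It has finite projective dimension, so it is free. Therefore $X((S/G_i)(a_i))\approx G_i(a_i)\approx0$, by (c) and Proposition \ref{prop:ci}. This proves the assertion.

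\smallskip
\noindent\textbf{Step 3: reduction to finite projective dimension.}
Let $X=X(S/I)$, with its sequence $0\to K_I\to X\to I\to0$. By Lemma \ref{lem:admissible}(4), embed $X$ in a free module $F_I$ with orientable cokernel $X_1$. Let $Y_I$ be the pushout of $I\leftarrow X\to F_I$. There are exact sequences
\begin{gather*}
0\to I\to Y_I\to X_1\to0,\qquad 0\to X\to I\oplus F_I\to Y_I\to0,\\
0\to K_I\to F_I\to Y_I\to0 .
\end{gather*}
The first shows that $Y_I$ is orientable. The second, with (a), Proposition \ref{prop:split}, and Step 2, gives $I\approx Y_I\oplus X\approx Y_I$. Thus $\langle I\rangle=\lambda(Y_I)$. In the same way we obtain $K_J$, $F_J$, and $Y_J$, with $\langle J\rangle=\lambda(Y_J)$.

\smallskip
\noindent\textbf{Step 4: comparison of $Y_I$ and $Y_J$.}
Because $X$ and $S$ are MCM, the connecting maps
\[
\RHom_S(K_I,S)\to\RHom_S(I,S)[1]\to\RHom_S(S/I,S)[2]
\]
are isomorphisms on cohomology in degrees at least $1$. By \eqref{eq:overS}, $\tau_{\ge1}\RHom_S(K_I,S)\cong C(I)(-\sigma)$, and likewise for $J$. The modules $K_I$ and $K_J$ have finite projective dimension. So (b) and Lemma \ref{lem:stable} show that $K_I$ is stably isomorphic to $K_J(-a)$. Adding free summands to the third sequence of Step 3 and to its analogue for $J$, we get exact sequences
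\[
0\to K\to F\to Y_I\to0,\qquad 0\to K\to F'\to Y_J(-a)\to0
\]
with the same $K$, and with $F$ and $F'$ free. The pushout $W$ of $F\leftarrow K\to F'$ fits into exact sequences $0\to F'\to W\to Y_I\to0$ and $0\to F\to W\to Y_J(-a)\to0$. By Proposition \ref{prop:layered},
\[
\langle I\rangle=\lambda(Y_I)=\lambda(W)=\lambda(Y_J)=\langle J\rangle .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:glicci}
If $R/I$ is Cohen--Macaulay and $\hgt I=c\ge1$, then $I$ is connected to $(x_0,\dots,x_{c-1})$ through finitely many basic double G-links. In particular, $I$ is glicci.
\end{corollary}
\begin{proof}
For both ideals, the $c$-th syzygy module of the quotient is free.
\end{proof}

\begin{corollary}\label{cor:curves}
Two equidimensional locally Cohen--Macaulay curves in $\PP^n$ are evenly G-linked if and only if their Rao modules are isomorphic up to a twist.
\end{corollary}
\begin{proof}
For the saturated ideal $I$ of such a curve, the only possibly nonzero cohomology of $C(I)$ is $\Ext^n_R(R/I,R)$. By local duality, it is a twist of the graded dual of the Rao module $H^1_\fm(R/I)$.
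\end{proof}

The next corollary applies to the polarization of monomial ideals. It also applies to the geometric polarization of \cite{FKRS25}, whenever the polarized Gr\"obner basis is again a Gr\"obner basis. Unlike the descent results of that paper, it has no $G_0$ hypothesis.

\begin{corollary}\label{cor:specialize}
Let $I'$ and $J'$ be evenly G-linked ideals of a polynomial ring $R'$. Let $R=R'/(\ell_1,\dots,\ell_s)$, where the $\ell_i$ are linear forms that are a regular sequence on both $R'/I'$ and $R'/J'$. If $I=I'R$ and $J=J'R$ are unmixed, then $I\sim J$.
\end{corollary}
\begin{proof}
All four ideals have the same height $c$. A free resolution of $R'/I'$ specializes to one of $R/I$, so $\Omega^c(R'/I')\otimes_{R'}R$ is a $c$-th syzygy module of $R/I$. The same holds for $J$. Thus condition (3) of Theorem \ref{thm:main} passes from $I',J'$ to $I,J$.
\end{proof}

\begin{remark}
The links in Corollary \ref{cor:glicci} cannot all be taken in the same direction. A general smooth curve of degree $20$ and genus $26$ in $\PP^4$ is arithmetically Cohen--Macaulay, but it cannot be obtained from a line by ascending biliaisons \cite[Example 4.3]{Har07}. In contrast to \cite{NR08, FKRS25}, we do not claim that the links are monomial or have shift $1$. We also give no bound on their number or degrees.
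\end{remark}

\subsection{Regular local rings}\label{ss:local}

In a local ring, the definitions above make sense without gradings. The Chow group $\CH^c(R)$ is the group of cycles of codimension $c$, modulo the cycles $z(R/(\fp,f))$ with $\hgt\fp=c-1$ and $f\notin\fp$. For a regular local ring, it vanishes for all $c\ge1$ if the ring contains a field \cite{Qui73, Pan03} or is unramified \cite[Corollary 6.4]{Ska17}. Whether it always vanishes is a question of Claborn and Fossum \cite{CF68}.

\begin{theorem}\label{thm:local}
For a regular local ring $(R,\fm)$, the following are equivalent:
\begin{enumerate}
\item $\CH^c(R)=0$ for all $c\ge1$;
\item Theorem \ref{thm:main}, without gradings, holds in $R$;
\item every Cohen--Macaulay ideal of positive height is connected to a complete intersection through finitely many basic double G-links.
\end{enumerate}
\end{theorem}
\begin{proof}
(1)$\Rightarrow$(2). In the preceding proofs, delete all degrees and twists, replace $n+1$ by $\dim R$, and read ``form'' and ``linear form'' as ``element of $\fm$''. The arguments use only that $R$ is regular, with one exception: the description of $\CH^c(\PP^n)$ in the proof of Proposition \ref{prop:K0}. Its role was to reduce to the cycles $z(R/(\fp_0,f))$, and hypothesis (1) makes the same reduction.

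(2)$\Rightarrow$(3) follows as in Corollary \ref{cor:glicci}.

(3)$\Rightarrow$(1). By \eqref{eq:bdl}, a basic double G-link preserves the class of $z(R/I)$ in $\CH^c(R)$. Complete intersections have class zero, so by (3) all Cohen--Macaulay ideals have class zero. Let $\fp$ be a prime of height $c$. We may assume that $c\ge2$, since $R$ is factorial. Choose a regular sequence of length $c$ in $\fp$. Let $T$ be the quotient of $R$ by this sequence, and $S$ the quotient by its first $c-2$ members. A high syzygy module $M$ of $R/\fp$ over $T$ is MCM over $T$, and $z(M)=\pm[\fp]$ in $\CH^c(R)$.

Write $M=F/N$, with $F$ a free $S$-module of rank at least $2$. Then $N$ is orientable. It has a frame of free layers with image $L\subseteq\fm N$, and by $(*)$ this is also a frame of $F$. So $F/L$ is an ideal $P\subset S$ of height two and projective dimension one, and $N/L$ is an ideal $I\subseteq P$ with $P/I\cong M$. Both $S/P$ and $S/I$ are Cohen--Macaulay. Hence $z(M)=z(S/I)-z(S/P)$ has class zero.
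\end{proof}

\end{document}
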